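\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\kk}{\Bbbk}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cir}{\operatorname{circ}}
\newcommand{\plat}{\operatorname{plat}}
\newcommand{\PS}{\textup{\textbf{PSPACE}}}

\title{The HOMFLY-PT homology of positive braids on a fixed number of strands is PSPACE-complete, and has torsion of every order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When the number of strands is fixed, the Hecke representation of a braid and the HOMFLY-PT polynomial of its closure can be computed in polynomial time. Both have categorifications, the Rouquier complex and the triply graded HOMFLY-PT homology, and one would like equally fast algorithms for the homology.

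We show that there are none, unless $\mathbf P=\PS$. For some fixed $n_0$, deciding whether a given graded piece of HOMFLY-PT homology vanishes is \PS-complete, already for knots given as closures of positive braids on $n_0$ strands. Over the integers we obtain an unconditional exponential lower bound: such a knot with $O(r)$ crossings can have a summand $\Z/a\Z$ for every $2\le a<2^r$. Both results come from a construction that realizes the homology of the independence complex of a graph inside the HOMFLY-PT homology of a positive braid, with a number of strands that depends only on the cutwidth of the graph.
\end{abstract}

\section{Introduction}

A \emph{braid} on $n$ strands is a family of $n$ disjoint paths climbing from one horizontal plane to another, considered up to isotopy. Braids form a group under stacking, generated by the elementary crossings $\sigma_1,\dots,\sigma_{n-1}$. A braid is \emph{positive} if it can be written without inverses. Joining the top of a braid to its bottom produces a link, its \emph{closure}.

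The number of strands is a very effective parameter for algorithms. The HOMFLY-PT polynomial is \textbf{\#P}-hard in general~\cite{JVW}, but it is a trace on the Hecke algebra, whose dimension $n!$ does not depend on the length of the braid. This gives the polynomial time algorithm of Morton and Short for fixed $n$~\cite{MS}. Maria and Queffelec~\cite{MQ} recently gave an optimized algorithm of this kind, which uses $O(n!\,N)$ algebraic operations for $N$ crossings.

Each ingredient of this algorithm has been categorified. The Hecke algebra becomes the category of Soergel bimodules, the image of a braid becomes its Rouquier complex~\cite{Rou}, and the trace becomes the triply graded \emph{HOMFLY-PT homology} of Khovanov and Rozansky~\cite{KR,Kh}. For positive braids, an extreme Hochschild degree of this homology records the weight filtration on the equivariant homology of a \emph{braid variety}, whose points are counted by the Hecke algebra~\cite{Trinh}. It is natural to ask whether fixing the number of strands makes the homology tractable too, at least for positive braids.

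\paragraph{Our results.}
We answer this question in the negative. Write $\HH^{t,q}(\beta;\kk)$ for the HOMFLY-PT homology of the closure of $\beta$ in Hochschild degree $0$, cohomological degree $t$ and internal degree $q$, with coefficients in a non-zero commutative ring $\kk$.

\begin{theorem}[see Section~\ref{sec:hard}]\label{thm:hard}
There is an integer $n_0$ such that the following problem is \PS-hard for every $\kk$: given integers $t,q$ and a positive braid word $\beta$ on $n_0$ strands whose closure is a knot, decide whether $\HH^{t,q}(\beta;\kk)=0$. For $\kk=\Q$ and $\kk=\mathbb F_p$ the problem is \PS-complete.
\end{theorem}

Thus, unless $\mathbf P=\PS$, HOMFLY-PT homology cannot be computed in time $f(n)N^{f(n)}$ for any function $f$. The same is true with the treewidth of a diagram in place of $n$, since a closed $n$-braid has treewidth $O(n)$. Over $\Z$ no assumption from complexity theory is needed.

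\begin{theorem}[see Section~\ref{sec:torsion}]\label{thm:torsion}
There is an integer $n_1$ with the following property. For every $r\ge2$ there is a positive braid $\beta$ on $n_1$ strands, with $O(r)$ crossings and closing to a knot, such that some group $\HH^{t,q}(\beta;\Z)$ has torsion subgroup $\bigoplus_{a=2}^{2^r-1}\Z/a\Z$.
\end{theorem}

This group has $p$-torsion for every prime $p<2^r$. By Chebyshev's bound, listing the orders in any cyclic decomposition of it takes $\Omega(2^r)$ bits.

Both theorems follow from a realization result. For a graph $\Gamma$, let $H_d(\Gamma;\kk)$ be the reduced homology, in dimension $d-1$, of its complex of independent sets. The \emph{cutwidth} of an ordering of the vertices is the largest number of edges that leave an initial segment.

\begin{theorem}[see Section~\ref{sec:real}]\label{thm:real}
Fix $\kappa\ge1$. Given a graph $\Gamma$ with $V\geq 1$ vertices, ordered with cutwidth less than $\kappa$, one can compute in polynomial time integers $t_*,q_*$ and a positive braid word $\beta$ on $16\kappa-12$ strands, with $O(V)$ crossings and closing to a knot, such that for every $\kk$,
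\[
\HH^{t_*-d,\,q_*}(\beta;\kk)\cong H_d(\Gamma;\kk)\qquad(0\le d\le V).
\]
\end{theorem}

The proof has three steps. In Section~\ref{sec:twist}, we twist each half of the strands many times, and show that the lowest internal degree is then governed by counting circles in planar diagrams. In Section~\ref{sec:graph}, we build a negative braid whose extremal diagrams model the independent sets of $\Gamma$. In Section~\ref{sec:positive}, we remove all negative crossings.

Our constants $n_0$ and $n_1$ are large, and we have not tried to reduce them. The other problem studied in~\cite{MQ}, the faithfulness of the Hecke representation over $\Z$, is not settled here.

\paragraph{Comparison with the literature.}
HOMFLY-PT homology is \textbf{\#P}-hard because its Euler characteristic is. This says nothing when the number of strands or the treewidth is bounded, since the polynomial is then easy~\cite{MS,Burton,MQ}. The homology has been computed for small knots~\cite{NS}, and by recursion for special positive braids such as torus braids~\cite{EH}. The closest work on complexity concerns Khovanov homology. Przytycki and Silvero conjectured that it is computable in polynomial time on a fixed number of strands~\cite{PS}. Kelom\"aki and Sch\"utz proved this for three strands, and for boundedly many extreme homological degrees on any fixed number of strands~\cite{KS}. Kegel realized every finite abelian group as a summand of Khovanov homology~\cite{Kegel}. Williamson found exponentially large torsion primes for Soergel bimodules as $n$ grows~\cite{Wil}, whereas $n$ is fixed in Theorem~\ref{thm:torsion}.

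We use several known ideas. Long twists approximate projectors, by work of Rozansky and Hogancamp~\cite{Roz,Hog}. The recursion of Section~\ref{sec:twist} lifts Deodhar's parabolic module~\cite{Deo}, with Rouquier complexes as standard objects~\cite{LW}, and our evaluation at a point with coordinates $0$ and $1$ is in the spirit of Lee's deformation~\cite{Lee}. Independence complexes were related to extreme Khovanov homology by Gonz\'alez-Meneses, Manch\'on and Silvero~\cite{GMS}, and our moves on graphs are cases of results of Csorba and Barmak~\cite{Cso,Bar}. The wires of Section~\ref{sec:graph} and the simulation of Section~\ref{sec:hard} are modeled on reconfiguration problems~\cite{HD,GKMP,Wro}.

\section{Preliminaries}

\subsection{Soergel bimodules and HOMFLY-PT homology}

We fix $\kk$ and drop it from the notation. Let $R=\kk[x_1,\dots,x_n]$ with $\deg x_i=2$, and let $s_i$ exchange $x_i$ and $x_{i+1}$. Shifts are defined by $M(j)_q=M_{q+j}$ and $X[1]^t=X^{t+1}$. Juxtaposition denotes the tensor product over $R$, and $\simeq$ denotes homotopy equivalence. Put
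\[
B_i=R\otimes_{R^{s_i}}R(1),\qquad T_{ij}=R\otimes_{R^{\langle s_i,s_j\rangle}}R(3)\quad(|i-j|=1).
\]
We use the multiplication $\varepsilon_i\colon B_i(-1)\to R$ and the bimodule maps
\[
\eta_i\colon R(-1)\to B_i,\quad 1\mapsto x_i\otimes1-1\otimes x_{i+1},
\qquad
\delta_i\colon B_i(1)\to B_iB_i,\quad f\otimes g\mapsto f\otimes1\otimes g.
\]
Define two complexes, both in cohomological degrees $-1$ and $0$:
\[
G_i=\bigl(B_i(-1)\xrightarrow{\varepsilon_i}R\bigr),\qquad F_i=\bigl(R(-1)\xrightarrow{\eta_i}B_i\bigr).
\]
Up to homotopy, the $G_i$ satisfy the braid relations and $G_i^{-1}=F_i(1)[-1]$ is an inverse of $G_i$~\cite{Rou,EK}. So every braid $\beta$ has a complex $G(\beta)$, with $G(\sigma_i)=G_i$. Applying Hochschild cohomology to each term and then taking cohomology gives HOMFLY-PT homology. It is an invariant of the closure, up to a shift determined by $n$ and the writhe~\cite{Kh,Kra}. In Hochschild degree $0$ the functor is $\Hom(R,-)$, which sends a bimodule to its elements that commute with $R$. We write
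\[
\HH^{t,q}(Y)=H^t(\Hom(R,Y))_q,\qquad \HH^{t,q}(\beta)=\HH^{t,q}(G(\beta)).
\]

We call $Y$ an \emph{extension} of $Y_1,\dots,Y_r$ if it is built from them by distinguished triangles, using each once. In a given bidegree, $\HH(Y)$ vanishes if all the $\HH(Y_i)$ do. The following standard facts are checked in Appendix~\ref{app:rouquier}.

\begin{lemma}\label{lem:basic}
Let $|i-j|=1$ and $T=T_{ij}$.
\begin{enumerate}
\item[(i)] $B_iB_jB_i\cong B_i\oplus T$. For $M\in\{B_i,T\}$, $F_iM\simeq M(1)$ and $G_iM\simeq M(-2)[1]$.
\item[(ii)] $F_i^p\simeq\bigl(R(-p)\to B_i(1-p)\to B_i(3-p)\to\dots\to B_i(p-1)\bigr)$, in degrees $-p,\dots,0$.
\item[(iii)] $F_iF_jF_i\simeq\bigl(R(-3)\to B_i(-2)\oplus B_j(-2)\to B_iB_j(-1)\oplus B_jB_i(-1)\to T\bigr)$, in degrees $-3,\dots,0$. Each of the six components of the first two maps inserts $\pm\eta_i$ or $\pm\eta_j$.
\item[(iv)] $G_iG_jB_i\simeq\bigl(T(-2)\to B_jB_i(-1)\bigr)$, in degrees $-2,-1$.
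\item[(v)] $B_i$ is an extension of $R(-1)$ and $F_i$, and also of $F_i^{-1}$ and $R(1)$.
\end{enumerate}
\end{lemma}

\subsection{Words, circles and evaluations}\label{sec:words}

For a word $w=i_1\cdots i_l$ in the letters $1,\dots,n-1$, let $B_w=B_{i_1}\cdots B_{i_l}$. Its lowest degree is $-|w|$. A \emph{generalized word} may also contain letters $T_{ij}$, each counted with length $3$.

The \emph{diagram} of an ordinary word is obtained by stacking Temperley--Lieb generators from bottom to top, the letter $i$ being a cap and a cup on strands $i$ and $i+1$. Let $\cir(w)$ be the number of circles in its closure. Inserting a letter changes this number by $\pm1$. We recall the monomial basis of the Temperley--Lieb algebra~\cite{FG}. The moves
\begin{equation}\label{eq:TL}
ij\leftrightarrow ji\quad(|i-j|>1),\qquad ii\to i,\qquad iji\to i\quad(|i-j|=1)
\end{equation}
take any word to a reduced one, whose diagram has no closed circle and determines it up to commutations. The second move deletes one closed circle, and the other two preserve the diagram.

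Up to a shift, $B_w$ is a commutative ring with one copy of the variables at each of the $l+1$ levels of the word. Let $S$ be a set of positions in $w$, which we call \emph{crossed}. There is a ring homomorphism $\mathrm{ev}_S\colon B_w\to R$ that sends the variables of the first level to $(x_1,\dots,x_n)$, exchanges entries $i$ and $i+1$ when passing a crossed letter $i$, and changes nothing at the other letters. If $f$ commutes with $R$, then
\begin{equation}\label{eq:support}
\mathrm{ev}_S(f)=0\quad\text{unless the product of the crossed transpositions is the identity.}
\end{equation}
Indeed, for any other product $\mathrm{ev}_S(f)$ is killed by some $x_a-x_b$ with $a\ne b$.

\subsection{Independence complexes and tracks}

A \emph{system} is a finite ordered set with two families of non-empty subsets, called \emph{forbidden} and \emph{required}. A subset is \emph{admissible} if it contains no forbidden set and meets every required set. The admissible sets span a chain complex, graded by cardinality. Its differential is the simplicial boundary with the inadmissible terms omitted. A graph $\Gamma$ is a system whose forbidden sets are its edges and which has no required set. Its homology is $H_*(\Gamma)$. A system has \emph{width} $b$ if every forbidden or required set lies within $b$ consecutive elements.

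A \emph{layout} of a graph on $\rho$ tracks consists of an ordering of the vertices, a non-empty interval of $\{1,\dots,\rho\}$ \emph{occupied} by each vertex, and a track for each edge. The ends of an edge must be consecutive among the vertices that occupy its track. We prove the next lemma in Appendix~\ref{app:graphs}.

\begin{lemma}\label{lem:layout}
For fixed $b$ and $\kappa$, the following conversions take polynomial time, multiply the number of elements by at most a constant, and preserve homology up to a computable shift.
\begin{enumerate}
\item[(i)] A system of width $b$ can be converted to a graph of cutwidth bounded in terms of $b$.
\item[(ii)] A graph of cutwidth less than $\kappa$ can be converted to a graph laid out on $4\kappa-3$ tracks.
\end{enumerate}
\end{lemma}

\section{Computing the lowest degree after a long twist}\label{sec:twist}

From now on $n=2m\ge4$. For an integer $k\geq1$, put
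\[
\Theta=(\sigma_1\cdots\sigma_{m-1})^m(\sigma_{m+1}\cdots\sigma_{n-1})^m,\qquad Z=G(\Theta^k).
\]
The braid $\Theta$ is a full twist on each half of the strands. A full twist commutes with each of its generators and is divisible by each of them. So for every $j\ne m$,
\begin{equation}\label{eq:div}
\Theta^k=\alpha_j\sigma_j^k\quad\text{with $\alpha_j$ positive.}
\end{equation}
The terms of the complex of a positive word vanish in negative internal degrees.

Let $Y$ be a bounded complex whose terms are sums of shifted bimodules $B_w$. We say that $q$ is \emph{in range} for $Y$ if $q<2k-m^2+q_{\min}$, where $q_{\min}$ is the lowest internal degree occurring in a term of $Y$.

\subsection{Standard complexes and initialization}

For $v\in S_n$, let $F_v$ be the product of the $F_i$ along a reduced word for $v$. By Lemma~\ref{lem:basic}(v),
\begin{equation}\label{eq:step}
F_vB_i\ \text{ is an extension of }\ F_{vs_i}\ \text{ and }\
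\begin{cases}F_v(-1)&\text{if }\ell(vs_i)>\ell(v),\\ F_v(1)&\text{if }\ell(vs_i)<\ell(v).\end{cases}
\end{equation}
A \emph{string} is a sequence $c$ of $m$ zeros and $m$ ones. Strings index the shortest representatives $u$ of the cosets $(S_m\times S_m)u$, by the rule that $c_i=0$ if and only if $u(i)\le m$. We write $F_c=F_u$, and note that $\ell(u)\le m^2$. The identity corresponds to $o=0^m1^m$.

\begin{lemma}\label{lem:init}
The complex $\Hom(R,Z)$ is zero in negative internal degrees. In internal degree $0$ it is one copy of $\kk$, placed at $t=0$. For every string $c\ne o$, $\HH(ZF_c)=0$.
\end{lemma}

\begin{proof}
The terms of $Z$ are sums of $R$ and of bimodules $B_w(-|w|)$ with $w$ non-empty. The latter start in degree $0$ with the multiples of $1$. By \eqref{eq:support}, applied with one crossed letter, no non-zero multiple of $1$ commutes with $R$. This proves the first two statements.

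Next, $\HH(F_v)=0$ for all $v\ne1$. Choose a reduced word for $v$ in which the largest letter $j$ occurs once. Then $F_v=XF_jY$, where $x_{j+1}$ commutes with the terms of $X$ and $Y$. The elements of $B_j$ that commute with $x_{j+1}$ form the image of $\eta_j$. The terms of $X$ and $Y$ are free on both sides, so $\eta_j$ induces an isomorphism $\Hom(R,XY(-1))\to\Hom(R,XB_jY)$. Its cone $\Hom(R,F_v)$ is acyclic.

Finally, \eqref{eq:step} shows that $Z$ is an extension of shifts of complexes $F_v$ with $v\in S_m\times S_m$. If $u\neq 1$ is a shortest coset representative, then $F_vF_u\simeq F_{vu}$ and $vu\ne1$.
\end{proof}

\subsection{Inductive step}

\begin{proposition}\label{prop:low}
Let $w$ be a generalized word, and let $q$ be in range for $B_w$.
\begin{enumerate}
\item[(i)] If $w$ contains a letter $T_{ij}$, then $\HH^{*,q}(ZB_w)=0$.
\item[(ii)] Otherwise $\HH^{*,q}(ZB_w)=0$ for $q<n-\cir(w)$. For $q=n-\cir(w)$ it is concentrated at $t=0$, where it is $0$ or $\kk$.
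\end{enumerate}
\end{proposition}

\begin{proof}
We start from $ZF_oB_w$ and absorb the letters one at a time into the factor $F_c$. There are three cases.

Suppose the next letter is $i$, and $c_i\ne c_{i+1}$. Let $c'$ be $c$ with these two entries exchanged. By \eqref{eq:step}, $F_cB_i$ is an extension of $F_{c'}$ and $F_c(-1)$ if $c_ic_{i+1}=01$, and of $F_{c'}$ and $F_c(1)$ if $c_ic_{i+1}=10$.

Suppose the next letter is $i$, and $c_i=c_{i+1}$. The representative $u$ satisfies $us_i=s_ju$ for some $j\ne m$, and this element is longer than $u$. The braid relations give $G_jF_c\simeq F_cG_i$. By \eqref{eq:div} and Lemma~\ref{lem:basic}(i),
\[
ZF_cB_i\simeq G(\alpha_j)F_cG_i^kB_i\simeq G(\alpha_j)F_cB_i(-2k)[k].
\]
This complex starts in degree at least $2k-m^2-1$. Every other letter of $w$ lowers degrees by at most its length, either as a tensor factor or through an earlier shift. So this piece contributes nothing in degree $q$.

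Suppose the next letter is $T=T_{ij}$. Write $F_c\simeq F_{c'}F_v$ with $v\in\langle s_i,s_j\rangle$ and lengths adding, where $c'$ is $c$ with the three relevant entries sorted. Then $F_cT\simeq F_{c'}T(\ell(v))$. Two adjacent entries among these three are equal in $c'$. The argument of the previous case shows that $ZF_cT$ is equivalent to a complex starting in degree at least $2k-m^2-3$. Again there is no contribution, and (i) follows.

For an ordinary word, the surviving pieces are indexed by \emph{colorings}. A coloring assigns a string to each level of $w$, starting with $o$. At a letter $i$, entries $i$ and $i+1$ must differ, and they are either kept or exchanged. By Lemma~\ref{lem:init} we may also require the last string to be $o$. A coloring $\varphi$ then contributes $\Hom(R,Z)(-\deg\varphi)$, where $\deg\varphi$ is the number of letters that keep $01$ minus the number that keep $10$.

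Orient the diagram upwards along color $0$ and downwards along color $1$. A cap or cup colored $01$ is a clockwise half-turn, and one colored $10$ is a counterclockwise half-turn. So $\deg\varphi$ is the net number of clockwise turns in the diagram. Close the left $m$ strands on the left and the others on the right. Each of the $n$ closing arcs makes one counterclockwise turn. Hence
\[
\deg\varphi=n+\#\{\text{clockwise circles}\}-\#\{\text{counterclockwise circles}\}\ge n-\cir(w).
\]
Equality forces every circle to be counterclockwise, so it holds for at most one coloring. Now (ii) follows from Lemma~\ref{lem:init}.
\end{proof}

\subsection{Identifying the generator}

We also need the maps between these lowest pieces. Consider the words
\[
D=(m)\,(m-1,\ m+1)\cdots(2,4,\dots,n-2),\qquad E=(1,3,\dots,n-1),
\]
and let $\bar D$ be $D$ read backwards. The diagram of $DE\bar D$ consists of $m$ nested caps and $m$ nested cups. For an ordinary word $u$, put $\langle u\rangle=DEuE\bar D$, and let $\plat(u)$ be the number of closed circles in the diagram of $EuE$. Then
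\[
n-\cir\langle u\rangle=m-\plat(u).
\]
For $f\in\Hom(R,B_{\langle u\rangle})$, define $\lambda(f)\in\kk$ as the value of $\mathrm{ev}_S(f)$ at $(x_1,\dots,x_n)=o$, where $S$ consists of the letters of $D$ and $\bar D$. Each letter of $D$ turns a pair $01$ into $10$. At every level between $D$ and $\bar D$, the variables therefore take the values $0101\cdots01$.

\begin{proposition}\label{prop:gen}
If $q=m-\plat(u)$ is in range for $B_{\langle u\rangle}$, then $\lambda$ induces an isomorphism $\HH^{0,q}(ZB_{\langle u\rangle})\to\kk$. Inserting a letter $i$ into $u$ by means of $\eta_i$ multiplies $\lambda$ by $(-1)^i$.
\end{proposition}

\begin{proof}
The last statement holds because $x_i-x_{i+1}=(-1)^i$ at the point $0101\cdots01$.

The group $\HH^{0,*}(ZB_{\langle u\rangle})$ is the quotient of $\Hom(R,B_{\langle u\rangle})$ by the elements $(\varepsilon_j\otimes1)g$, with $j\ne m$ and $g\in\Hom(R,B_jB_{\langle u\rangle})$. On such an element, $\lambda$ is the value of $\mathrm{ev}_S(g)$ at $o$. Since $o_j=o_{j+1}$, this value does not change if we also cross the first letter $j$. It is then zero by \eqref{eq:support}. So $\lambda$ is well defined on the quotient.

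By Proposition~\ref{prop:low}, it remains to find $f$ of degree $q$ with $\lambda(f)=\pm1$. Start with $1\in R$. For each letter $i$ of $D$ in turn, insert $ii$ in the middle of the current word using $\delta_i\eta_i$. This preserves the degree. When both new letters are crossed, it multiplies the value by $x_i-x_{i+1}=-1$. Then insert the letters of $E$ using the maps $\eta_i$. We obtain an element of $\Hom(R,B_{DE\bar D})$ of degree $m$ and value $\pm1$.

The moves \eqref{eq:TL} reduce $EuE$ to $E$, and use $ii\to i$ exactly $\plat(u)$ times. We run them backwards. A commutation preserves degree and value. The map $\delta_i$ lowers the degree by $1$ and preserves the value. The map $(1\otimes\eta_j\otimes1)\delta_i\colon B_i\to B_iB_jB_i$ preserves the degree and multiplies the value by $\pm1$. This produces the required $f$.
\end{proof}

\section{Encoding a graph in a braid}\label{sec:graph}

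\begin{proposition}\label{prop:graph}
Fix $\rho$ and let $n=4\rho$. From a graph $\Gamma$ with $V$ vertices laid out on $\rho$ tracks, one can compute in polynomial time a word $\gamma$ of length $N=O(V)$ in the $\sigma_i^{-1}$, whose permutation is an $n$-cycle, and integers $t_0,q_0=O(N)$, with the following property. Let $F(\gamma)$ be the corresponding product of complexes $F_i$, and let $Y=B_{DE}F(\gamma)B_{E\bar D}$. If $q_0$ is in range for $Y$, then
\[
\HH^{*,q}(ZY)=0\quad(q<q_0),\qquad \HH^{t_0-d,\,q_0}(ZY)\cong H_d(\Gamma)\quad(d\in\Z).
\]
\end{proposition}

This section is devoted to the proof.

\subsection{Blocks and states}

For $1\le a\le m$, shade the \emph{column} $a$ between strands $2a-1$ and $2a$. The letter $2a-1$ \emph{cuts} column $a$, and the letter $2a$ \emph{joins} columns $a$ and $a+1$. A word $u$ defines a graph $\Lambda$, with a vertex for each segment into which the columns are cut and an edge for each join. The circles counted by $\plat(u)$ bound a planar surface that retracts onto $\Lambda$. In terms of the Betti numbers of $\Lambda$,
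\begin{equation}\label{eq:tait}
\plat(u)=b_0(\Lambda)+b_1(\Lambda)=2b_1(\Lambda)+m+\#\text{cuts}-\#\text{joins}.
\end{equation}

Track $\tau$ consists of a left column $2\tau-1$ and a right column $2\tau$. We build $F(\gamma)$ from three kinds of blocks, each of which we replace by its model from Lemma~\ref{lem:basic}.
\begin{itemize}
\item A \emph{fixed block} is $F_i^2$ or $F_i^3$. We call $F_i^2$ a fixed cut or a fixed join, according to the parity of $i$.
\item A \emph{gate} on column $a$ is $F_{2a-1}$. Its term $R(-1)$ is called \emph{active}.
\item A \emph{switch} is $F_iF_jF_i$, where $i$ cuts one column of a track and $j$ joins the two columns of that track. It is a left or a right switch according to the column cut. We name its terms other than $T_{ij}$ by their words:
\[
{\downarrow}=ji,\qquad{\uparrow}=ij,\qquad{\circ}=i,\qquad{\updownarrow}=j,\qquad\varnothing=\text{the empty word}.
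\]
\end{itemize}
These blocks are grouped into three gadgets.
\begin{itemize}
\item A \emph{gap} on a track is a fixed join of its two columns, fixed cuts of both, and another fixed join.
\item A \emph{wire} on a track is a sequence of seven switches, alternately left and right, starting with a left one.
\item A \emph{vertex gadget} on tracks $a,\dots,b$ starts with fixed joins of columns $2\tau$ and $2\tau+1$ for $a\le\tau<b$. It continues with fixed cuts of columns $2a,\dots,2b-1$, the same fixed joins again, and a gate on column $2a-1$.
\end{itemize}

Begin with a gap on every track. Then, for each vertex $v$ in order, place a vertex gadget on the tracks of $v$. Follow it on each of these tracks by a wire, if an edge on that track goes from $v$ to a later vertex, and by a gap otherwise. Finish with fixed cuts of all columns, followed by fixed blocks that spell a reduced word for the longest permutation. Every permutation is the product of a subword of this last word. So we can choose its exponents in $\{2,3\}$ to make the permutation of $\gamma$ an $n$-cycle.

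A \emph{state} $s$ is a choice of a term other than $T_{ij}$ in every block. It gives a term $B_{\langle u(s)\rangle}(j(s))$ of $Y$. Put
\[
q(s)=m-\plat(u(s))-j(s),\qquad q_0=\min_s q(s),
\]
and call $s$ \emph{extremal} if $q(s)=q_0$. Filter $\Hom(R,ZY)$ by the cohomological degree in $Y$. By Propositions~\ref{prop:low} and~\ref{prop:gen}, the first page of the spectral sequence vanishes in internal degrees below $q_0$. In degree $q_0$ it has a single row, with one copy of $\kk$ for each extremal state. Hence $\HH^{*,q_0}(ZY)$ is the cohomology of a complex $\mathcal K$ spanned by the extremal states.

\subsection{Finding the extremal states}

Suppose a fixed block is not at its last term, and replace its term by the last one. Either the word is unchanged and $j(s)$ grows by at least $2$, or one letter is inserted and $j(s)$ grows by at least $3$. In both cases $q(s)$ decreases. We therefore assume that all fixed blocks are at their last terms. The part of $\gamma$ after the final cuts then adds a constant to $\plat$, and we ignore it. By \eqref{eq:tait} and the shifts in Lemma~\ref{lem:basic},
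\[
q(s)=\text{constant}-2g(s),\qquad
g(s)=b_1(\Lambda(s))-\#{\updownarrow}-\#\varnothing-\#\{\text{active gates}\}.
\]

Consider first the states without $\varnothing$. Up to homotopy, we can describe $\Lambda(s)$ as follows. Every gate and every switch cuts its column. An active gate adds an edge between the two resulting segments. A switch has two potential edges from the other column of its track: a \emph{lower} edge, to the segment below the cut, and an \emph{upper} edge, to the segment above. The terms $\downarrow,\uparrow,\circ,\updownarrow$ contain the lower edge, the upper edge, neither, and both.

When all potential edges are present, the graph consists of the following pieces and some isolated edges.
\begin{itemize}
\item There is a cycle $C_v$ for every vertex $v$ of $\Gamma$, and these cycles are disjoint. The cycle $C_v$ crosses the columns of $v$ once below the cuts of its gadget and once above, and it is closed by the gate. Its other non-fixed edges are the upper edge of the last switch of each incoming wire, and the lower edge of the first switch of each outgoing wire.
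\item For every edge $vv'$ there is a chain of six bigons connecting $C_v$ to $C_{v'}$. The $i$-th bigon consists of the upper edge of switch $i$ and the lower edge of switch $i+1$.
\end{itemize}
Call one of these cycles or bigons \emph{complete} in $s$ if all its edges are present. Say that a wire \emph{conducts} if each of its bigons has at least one edge. Deleting one edge from each complete cycle or bigon, and one more from each conducting wire, leaves a forest. So
\begin{equation}\label{eq:betti}
0\le b_1(\Lambda(s))-\#\{\text{complete }C_v\}-\#\{\text{complete bigons}\}\le\#\{\text{conducting wires}\}.
\end{equation}

\begin{lemma}\label{lem:wire}
For a wire without $\varnothing$, let $\omega$ be the number of complete bigons minus the number of switches $\updownarrow$. Then $\omega\le3$, and $\omega\le1$ if the wire conducts. The states with $\omega=3$ are the cells of a path with vertices $p_0,\dots,p_7$. Here $p_0={\downarrow\uparrow\downarrow\uparrow\downarrow\uparrow\downarrow}$, and $p_i$ is obtained from $p_{i-1}$ by reversing the $i$-th arrow. The edge from $p_{i-1}$ to $p_i$ has $\circ$ in position $i$ if $i$ is odd, and $\updownarrow$ if $i$ is even.
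\end{lemma}

\begin{proof}
A switch between two complete bigons is $\updownarrow$. So $\omega$ is at most the number of maximal runs of complete bigons, which is at most $3$. In a conducting wire the bigons contain $6+\#\{\text{complete bigons}\}$ edges, while the switches supply at most $7+\#{\updownarrow}$. This gives $\omega\le1$.

We have $\omega=3$ exactly when there are three runs and every $\updownarrow$ lies inside a run. The set of complete bigons is then one of
\[
246,\quad1246,\quad146,\quad1346,\quad136,\quad1356,\quad135.
\]
Each four-element set determines all seven switches. The three-element sets determine all but switch $1$, $3$, $5$ and $7$ respectively, and that switch may be $\downarrow$, $\circ$ or $\uparrow$. These are the fifteen states listed.
\end{proof}

A complete $C_v$ needs an active gate. Together with \eqref{eq:betti} and Lemma~\ref{lem:wire}, this shows that $g(s)$ is at most three times the number of wires. Equality holds if and only if every wire has $\omega=3$ and $C_v$ is complete for every active gate. Among the fifteen states of a wire, only $p_0$ contains the lower edge of the first switch, and only $p_7$ contains the upper edge of the last switch. So the states that maximize $g$ are the following:
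\begin{quote}
$(*)$ The active gates form an independent set $I$ of $\Gamma$. A wire is at $p_0$ if its earlier end is in $I$, at $p_7$ if its later end is in $I$, and at an arbitrary cell of its path otherwise.
\end{quote}

No state containing $\varnothing$ is extremal. Replacing $\varnothing$ by $\updownarrow$ adds a join, so it does not decrease $g$. If such a state were extremal, successive replacements would end at a state of the form $(*)$, with $g$ constant throughout. But in $(*)$ every $\updownarrow$ lies between two complete bigons, so its join lies on a cycle. The last replacement would thus increase $g$, a contradiction. Hence $(*)$ describes all extremal states. In particular, $q_0$ can be computed from any one of them.

\subsection{Correctness}

By Proposition~\ref{prop:gen}, the differential of $\mathcal K$ is obtained from that of $Y$ by replacing each $\eta_i$ with the constant $(-1)^i$. In a switch, all six coefficients from Lemma~\ref{lem:basic}(iii) become $\pm1$, and $d^2=0$ still holds on $\varnothing$. After changing signs of generators within the block, we get $d({\circ})=d({\updownarrow})={\uparrow}-{\downarrow}$.

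Thus $\mathcal K$ is the subcomplex, spanned by the states $(*)$, of a tensor product. This product has a factor $\kk\to\kk$ for each gate, and a factor for each wire which is the cellular chain complex of a path. Let $t_0$ be minus the number of switches. A state lies in cohomological degree $t_0-d$, where $d$ is $|I|$ plus the number of wires that are at an edge of their path.

Apply the augmentation to every path. This is a chain map from $\mathcal K$ to the chain complex of independent sets of $\Gamma$. Filter both sides by $|I|$. Over a fixed $I$, the map is the augmentation of a product of paths and points, so it is a quasi-isomorphism. The whole map is therefore a quasi-isomorphism, which proves Proposition~\ref{prop:graph}.\qed

\section{Making the braid positive}\label{sec:positive}

The complex $ZY$ still contains negative crossings, and the bimodules $B_{DE}$ and $B_{E\bar D}$. We replace both by positive braids. In this section $n$ is fixed, and constants may depend on it.

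\subsection{Full twists acting by shifts}

Write $X\approx X'$ if one passes from $X$ to $X'$ by homotopy equivalences and by the replacements
\[
G_iG_jB_i\rightsquigarrow B_jB_i(-1)[1],\qquad B_iB_jB_i\rightsquigarrow B_i\qquad(|i-j|=1),
\]
made inside tensor products. By Lemma~\ref{lem:basic}, each replacement discards a complex with a tensor factor $T_{ij}$. So Proposition~\ref{prop:low}(i) gives $\HH^{*,q}(ZX)\cong\HH^{*,q}(ZX')$, as long as $q$ is in range for the discarded complexes.

For each $i$ choose a neighbor $j=i\pm1$, and put $L_i=\sigma_j\sigma_i^2\sigma_j$. Then $\Omega_i=L_i\sigma_i^2$ is a full twist on three strands. Let $\Delta^2$ be the full twist on all $n$ strands.

\begin{lemma}\label{lem:shift}
$G(\Omega_i)B_i\approx B_i(-6)[4]$ and $G(\Delta^2)B_E\approx B_E(-2m^2-2m)[2m^2]$.
\end{lemma}

\begin{proof}
We have
\[
G(L_i)B_i\approx G_jG_iB_jB_i(-1)[1]\approx B_iB_jB_i(-2)[2]\approx B_i(-2)[2],
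\]
and $G_i^2$ contributes $(-4)[2]$. Next, $\Delta^2$ is the product of the $m$ braids $\sigma_{2a-1}^2$ with the $2$-cable of the full twist on $m$ strands. This cable is a product of $m(m-1)$ braids of the form $\sigma_{2a}\sigma_{2a+1}\sigma_{2a-1}\sigma_{2a}$. Each acts on $B_E$ by $(-2)[2]$. For instance, when $a=1$,
\[
G_2G_3G_1G_2B_1B_3\approx G_2G_3B_2B_1B_3(-1)[1]\approx B_3B_2B_3B_1(-2)[2]\approx B_1B_3(-2)[2].
\]
Adding up the shifts gives the result.
\end{proof}

\subsection{A bound that does not depend on the twisting}

\begin{lemma}\label{lem:slope}
For every $b$ there is a constant $C$ with the following property. Let $X$ be a tensor product, in any order, of at most $b$ bimodules $B_i$, of $M$ complexes $G_i$, and of at most $b+1$ complexes $G(\Omega^l)$. Here each $\Omega$ is $\Theta$ or some $\Omega_i$, and the exponents $l\ge0$ are arbitrary. If $\HH^{t,q}(X)\ne0$, then
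\[
t+q\ge-C\qquad\text{and}\qquad t\ge-M-C(|t+q|+1).
\]
\end{lemma}

\begin{proof}
A shift $(-d)[e]$ raises $t+q$ by $d-e$, which we call its \emph{weight}. The bimodule $B_i$ is an extension of $G_i(1)[-1]$ and $R(1)$, of weights $0$ and $-1$. The complex $G_i^2$ is an extension of $G_i$ and $G_iB_i(-1)[1]\simeq B_i(-3)[2]$. It is therefore an extension of $G_i$, $G_i(-2)[1]$ and $R(-2)[2]$, all of non-negative weight.

For $v\in S_n$, let $G_v$ be the product of the $G_i$ along a reduced word. By induction on the number of factors, any product of complexes $G_i$ and $b'$ bimodules $B_i$ is an extension of complexes $G_v$ shifted with weight at least $-b'$. The terms of $G_v$ have $q\ge0$ and $t\ge-n^2$. So the homology of such a product lies in the region
\begin{equation}\label{eq:half}
t+q\ge-b'-n^2.
\end{equation}
This proves the first inequality.

The inclusion of the last term $R\to G(\Omega)$ gives a map $G(\Omega^l)\to G(\Omega^{l+1})$. Its cone is an extension of complexes $G(\Omega^l)B_w(-|w|)[|w|]$, where $w$ is a non-empty subword of $\Omega$, so that $|w|\le n^2$. As in \eqref{eq:div}, $\Omega^l=\alpha\sigma_i^l$, where $\alpha$ is positive and $i$ is the first letter of $w$. Hence $G(\Omega^l)B_w\simeq G(\alpha)B_w(-2l)[l]$, and this shift has weight $l$. By \eqref{eq:half}, the cone, tensored with the other factors of $X$, has homology only where $t+q\ge l-b-2n^2$.

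Consequently $\HH^{t,q}(X)$ does not depend on an exponent $l$ once $l>t+q+b+2n^2$. We may thus assume that all exponents are at most $|t+q|+b+2n^2+1$. The second inequality follows, because $-t$ is at most the total number of factors $G_i$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:real}}\label{sec:real}

By Lemma~\ref{lem:layout}(ii), we may assume that $\Gamma$ is laid out on $\rho=4\kappa-3$ tracks. Let $n=4\rho$, and take $\gamma$ of length $N$ from Proposition~\ref{prop:graph}. The twist $\Delta^2$ is central and each $\Delta^2\sigma_i^{-1}$ is positive. So $\gamma^+=\gamma\Delta^{2N}$ is given by a positive word of length $O(N)$. For a word $w=i_1\cdots i_l$, write $L(w)=L_{i_1}^p\cdots L_{i_l}^p$, and define
\[
\beta=\Theta^k\;L(DE)\;\gamma^+\;L(E\bar D).
\]
This braid is positive. It has the same permutation as $\gamma$, so it closes to a knot.

We take $p=C_1N$ and then $k=C_2N$, for large constants $C_1$ and $C_2$. The condition on $C_1$ appears below and does not involve $k$. Once $C_1$ is fixed, the internal degrees that we examine are at most $O(N)$, and the complexes to the right of $Z$ start in degree at least $-O(N)$. A large enough $C_2$ therefore puts all these degrees in range.

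The complex $G(\gamma)$ is a shift of $F(\gamma)$. By Lemma~\ref{lem:shift} and Proposition~\ref{prop:graph}, there are explicit integers $t_1,q_1=O(N)$ such that $Y^+=B_{DE}G(\gamma^+)B_{E\bar D}$ satisfies
\begin{equation}\label{eq:plus}
\HH^{*,q}(ZY^+)=0\quad(q<q_1),\qquad\HH^{t_1-d,\,q_1}(ZY^+)\cong H_d(\Gamma).
\end{equation}

Now $G(L_i^p)\simeq G(\Omega_i^p)G_i^{-2p}$. By Lemma~\ref{lem:basic}(ii), this is an extension of one \emph{bad} piece $G(\Omega_i^p)$ and of the \emph{good} pieces $G(\Omega_i^p)B_i(2j-1)[-j]$ for $1\le j\le2p$. By Lemma~\ref{lem:shift}, a good piece may be replaced by
\[
B_i(-2p-1-2e)[2p+e],
\]
where $e=2p-j\ge0$ is its \emph{excess}.

Let $b=2|DE|$ be the number of factors $L_i^p$ in $\beta$, and expand all of them. We examine the bidegrees
\[
\bigl(t-2pb,\ q_1+(2p+1)b\bigr),\qquad t_1-V-1\le t\le t_1+1.
\]
Take a piece with $a$ bad factors, whose good factors have total excess $e$. It contributes $\HH^{t',q'}(X)$, where $X$ is the product of $Z$, of $G(\gamma^+)$, of $a$ complexes $G(\Omega_i^p)$ and of $b-a$ unshifted bimodules $B_i$, and where
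\[
t'=t-2pa+e,\qquad q'=q_1+(2p+1)a-2e.
\]

Suppose that $a\ge1$ and that this group is non-zero. We have $t'+q'=t+q_1+a-e$. The first inequality of Lemma~\ref{lem:slope} gives $e=O(N)$, and hence $|t'+q'|=O(N)$. The second inequality then gives $t'\ge-O(N)$. On the other hand, $t'\le-2p+O(N)$. None of the implied constants depends on $p$ or $k$, so this is impossible when $C_1$ is large.

If $a=0$ and $e>0$, then $X=ZY^+$ and $q'<q_1$, so the group vanishes by \eqref{eq:plus}. Only the piece with $a=e=0$ remains. The long exact sequences and \eqref{eq:plus} give the theorem, with $t_*=t_1-2pb$ and $q_*=q_1+(2p+1)b$.\qed

\section{Proving hardness and finding torsion}

By Theorem~\ref{thm:real} and Lemma~\ref{lem:layout}(i), it is enough to construct systems of bounded width with suitable homology. We describe them by \emph{variables}. A variable is a required set, whose elements are its \emph{values}, and different variables are disjoint. An admissible set chooses a non-empty set of values for each variable, that is, a cell in a product of simplices. If all elements belong to variables, the complex of the system is the cellular chain complex of the union of the admissible cells, shifted by the number of variables.

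\subsection{Simulating a computation}\label{sec:hard}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Membership in \PS{} is shown in Appendix~\ref{app:upper}. For hardness, fix a one-tape Turing machine that decides a \PS-complete language within the space of its padded input. View it as a cellular automaton $f$ of radius $1$ on words of length $r$ over a fixed alphabet $A$. We may assume that it accepts by writing a special letter in the first cell, where that letter then stays. Let $c_0$ be the initial word. If it is accepted, this happens in fewer than $|A|^r$ steps.

Add a counter $j$ modulo $|A|^r$, written in base $|A|$ with one digit per cell and the most significant digit first. A pair $(c,j)$ is a word of length $r$ over a fixed alphabet $\Sigma$. Call it \emph{marked} if $c$ starts with the accepting letter. Define
\[
\Phi(c,j)=\begin{cases}(c_0,0)&\text{if $j=|A|^r-1$ and $(c,j)$ is not marked},\\(f(c),j+1)&\text{otherwise}.\end{cases}
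\]
Let $\mathcal G$ be the graph on $\Sigma^r$ with the edges $\{u,\Phi(u)\}$. If $c_0$ is accepted, every orbit of $\Phi$ reaches a marked word. If not, $(c_0,0)$ lies on an unmarked cycle. Every orbit in its component enters this cycle, and $\Phi$ preserves marked words, so the component has no marked word. Thus $c_0$ is accepted if and only if every component of $\mathcal G$ contains a marked word.

The map $\Phi$ can be checked locally. A \emph{tile} at position $i$ records the letters at positions $i-1,i,i+1$, the incoming carry, the resulting outgoing carry, and a reset bit. At position $r$ the incoming carry must be $1$. At position $1$ the reset bit must say that the outgoing carry is $1$ and the letter is not accepting. Adjacent tiles are \emph{compatible} if they agree on their common letters, their common carry and the reset bit. A tile has a \emph{source} letter, its middle one, and it determines a \emph{target} letter by the rule defining $\Phi$. Compatible sequences of $r$ tiles correspond to words $u$, with source word $u$ and target word $\Phi(u)$.

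Our system has one variable for each position. Its values come in four \emph{phases}: a letter of $\Sigma$ in phase $0$ or $3$, or a tile in phase $1$ or $2$. Two values of the same variable are forbidden together, except for the pairs
\[
\{(\operatorname{source}\theta,0),(\theta,1)\},\quad\{(\theta,1),(\theta,2)\},\quad\{(\theta,2),(\operatorname{target}\theta,3)\},\quad\{(a,3),(a,0)\}.
\]
Two values at positions $i$ and $i+1$ are forbidden together unless their phases are equal, or the left phase is odd and the right one is even. They are also forbidden together if they are incompatible tiles. The width of this system is bounded by a constant.

Let $X$ be the resulting cell complex. A vertex of $X$ has one odd phase on a prefix and one even phase on the remaining suffix. Assign to it a word as follows.
\begin{itemize}
\item For phases $(1,0)$ or $(1,2)$, replace the tiles by their sources.
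\item For phases $(3,2)$, replace the tiles by their targets.
\item For phases $(3,0)$, read the letters.
\end{itemize}
The only ambiguity is for a vertex entirely in phase $2$, which gives both $u$ and $\Phi(u)$. So every vertex determines a component of $\mathcal G$, and this component is constant along the edges of $X$.

Conversely, moving the boundary between prefix and suffix connects every vertex to a word in phase $0$. Moreover $u$ is connected to $\Phi(u)$ by four sweeps: from phase $0$ to $1$ rightwards, to $2$ leftwards, to $3$ rightwards, and to $0$ leftwards. Hence the components of $X$ are those of $\mathcal G$.

Finally add one element $\dagger$, belonging to no variable. Forbid it together with every value at position $1$, except the accepting letters in phase $0$. The admissible sets containing $\dagger$ are then exactly the marked words in phase $0$, with $\dagger$ added. The homology of the system in degree $r$ is therefore the free $\kk$-module on the components of $\mathcal G$ with no marked word. It vanishes if and only if $c_0$ is accepted.
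\end{proof}

\subsection{Torsion of every order}\label{sec:torsion}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
A \emph{bit} is a variable with values $0$ and $1$, forbidden together. An \emph{angle} is a variable with values in $\Z/10\Z$, in which non-adjacent values are forbidden together. The cells of an angle form the circle $\mathbb R/10\Z$. Write $y\sim y'$ if $y-y'\in\{-2,\dots,2\}$ modulo $10$. To impose a relation is to forbid every choice of one value for each of its variables that violates it.

Take an angle $\xi_0$ and the constant $y_0=0$. For $1\le i\le r$, take a bit $b_i$ and angles $\xi_i,y_i$, and impose
\[
\xi_i\sim\xi_{i-1},\qquad y_i\sim2y_{i-1}+b_i\xi_{i-1}.
\]
Add a free angle $z$ and two elements $\nu,\nu'$ that belong to no variable. Forbid $\{\nu,\nu'\}$. Forbid $\nu$ together with any non-zero value of $z$, and forbid $\nu'$ together with any pair of values violating $z\sim y_r$. This system has $O(r)$ elements and bounded width. Its complex is a direct sum over the values of the bits. Fix these values, and put $a=\sum_ib_i2^{r-i}$.

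Let $X$ be the cell complex of the angles $\xi_i$ and $y_i$. Add these angles one at a time. On a cell of the earlier angles, the right-hand side of the new relation takes values among four consecutive residues. The allowed cells of the new angle therefore form a non-empty path. Filtering by the dimension of the earlier cell shows that forgetting the new angle is an isomorphism on homology. So $\xi_0\colon X\to\mathbb R/10\Z$ is an isomorphism on homology.

The continuous map $y_i-2y_{i-1}-b_i\xi_{i-1}\colon X\to\mathbb R/10\Z$ has image in the arc $[-2,2]$. Indeed, it lifts to an affine function on each cell, whose values at the vertices lie in $[-2,2]+10\Z$ and change by at most $2$ along an edge. This map is thus null-homotopic, and so is $\xi_i-\xi_{i-1}$. By induction, $y_r$ acts on $H_1(X)=\Z$ as multiplication by $a$.

Up to a shift, the complex of the system is the mapping cone of
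\[
C_*(X\times\{0\})\oplus C_*(X')\longrightarrow C_*(X\times\mathbb R/10\Z),
\]
where $X'$ is defined by $z\sim y_r$. As above, $X'\to X$ is an isomorphism on homology, and $z$ is homotopic to $y_r$ on $X'$. The two subcomplexes therefore give the classes $(1,0)$ and $(1,a)$ in $H_1(X\times\mathbb R/10\Z)=\Z^2$. The map on $H_0$ has kernel $\Z$. So the first homology group of the cone is $\Z/a\Z\oplus\Z$. Summing over $0\le a<2^r$ gives the stated torsion subgroup.
\end{proof}

\appendix

\section{Basic facts about Rouquier complexes}\label{app:rouquier}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
Let $\partial_i g=(g-s_ig)/(x_i-x_{i+1})$, and define $\mu\colon B_iB_i\to B_i(-1)$ by $f\otimes g\otimes h\mapsto f\,\partial_ig\otimes h$. The ring $R$ is free over $R^{s_i}$ with basis $1,x_i$. So $\delta_i$ and $\mu$ form a split exact sequence
\[
0\to B_i(1)\to B_iB_i\to B_i(-1)\to0.
\]
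Either insertion of $\eta_i$ is a section of $\mu$, and either application of $\varepsilon_i$ is a retraction of $\delta_i$. Next,
\[
\mu(1\otimes\varepsilon_j\otimes1)\circ(1\otimes\eta_j\otimes1)\delta_i=\partial_i(x_j-x_{j+1})=-1.
\]
This exhibits the summand $B_i$ in the standard decomposition $B_iB_jB_i\cong B_i\oplus T$, which holds over $\Z$~\cite{EK,Kra}. We now cancel isomorphisms by Gaussian elimination.

(i) The split sequence gives $F_iB_i\simeq B_i(1)$. The same argument applies to $T$, which also has the form $R\otimes_{R^{s_i}}M'$. The formula for $G_i$ follows by inverting $F_i$.

(ii) This follows by induction on $p$, applying (i) to the terms $B_i$ of $F_i^{p-1}$.

(iii) In the cube $F_iF_jF_i$, cancel the image of $\delta_i$ in $B_iB_i$ against the summand $B_i$ of $B_iB_jB_i$. Both copies of $B_i(-2)$ map isomorphically to what remains of $B_iB_i$. Cancel one of them. The other one then maps by $\pm\eta_j$ to both $B_iB_j$ and $B_jB_i$. The remaining components of the first two maps are unchanged.

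(iv) The complex $G_iG_jB_i$ is $B_iB_jB_i(-2)\to B_jB_i(-1)\oplus B_iB_i(-1)\to B_i$. Cancel the image of $\delta_i$ against the last term. Then cancel the rest of $B_iB_i(-1)$ against the summand $B_i(-2)$ of the first term.

(v) These are the triangles given by the two-term complexes $F_i$ and $F_i^{-1}=(B_i\to R(1))$.
\end{proof}

\section{Basic facts about independence complexes}\label{app:graphs}

We use two moves on systems.

\emph{Move 1.} Drop a required set $Q$, and add a new element $z$ that is forbidden together with each element of $Q$. In the new complex, the admissible sets disjoint from $Q$ span a subcomplex. It is acyclic, since $z$ is a cone point. The quotient is the old complex, so homology is unchanged.

\emph{Move 2.} Given subsets $N_1,\dots,N_r$, add new elements $a_1,\dots,a_r$. Require the set of all of them, and forbid $a_i$ together with each element of $N_i$. Up to a shift by $1$, this has the same effect on homology as forbidding every set that meets all the $N_i$. To see this, send $I\cup\{a_i\}$ to $I$, and send sets with several $a_i$ to zero. With the $a_i$ ordered last, this is a chain map. Filter it by $|I|$. Over a set $I$ that misses some $N_i$, it is the augmentation of the simplex on $\{a_i:N_i\cap I=\emptyset\}$, so it is a quasi-isomorphism.

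Move 2, followed by Move 1 for the new required set, attaches a \emph{star} with center $z$ and leaves $a_i$.

\begin{proof}[Proof of Lemma~\ref{lem:layout}]
(i) Replace each forbidden set by a star whose sets $N_i$ are its one-element subsets. Remove each required set by Move 1. Place the new vertices just after the least element of the set they replace. A cut is then crossed only by edges coming from a bounded number of sets of bounded size.

(ii) We need two special stars. The first has $N_1=\{u\}$ and $N_2=\{v\}$, and shows that subdividing an edge $uv$ by three vertices shifts homology by $1$. For the second, take four vertices in cyclic order, and let the $N_i$ be the four pairs of neighbors. A set meets all these pairs exactly when it contains two opposite vertices. So, up to a shift by $1$, the two diagonal edges can be replaced by a $3\times3$ grid with the four vertices as corners.

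Call the tracks $1,5,\dots,4\kappa-3$ \emph{lanes}. We place the vertices in order. Every edge with exactly one end already placed is kept on a lane of its own. The contents of two adjacent lanes can be exchanged, using these lanes and the three tracks between them. Number these five tracks $1,\dots,5$.

If only one of the two lanes carries an edge, subdivide it by three vertices that occupy all five tracks, and let it continue on the other lane. If both lanes carry edges, subdivide them by $u_1,u_2,u_3$ and $v_1,v_2,v_3$, the first edge being on the left. Replace $u_1u_2$ and $v_1v_2$ by a grid with bottom corners $u_1,v_1$ and top corners $v_2,u_2$, listed from left to right. Place the grid row by row, from left to right, with the three vertices of each row occupying $\{1,2\}$, $\{2,3,4\}$ and $\{4,5\}$. Vertical edges use tracks $1,3,5$, and horizontal edges use tracks $2,4$. Finally place $v_3$ on track $1$ and $u_3$ on track $5$.

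To place a vertex $v$ of the original graph, use $O(\kappa^2)$ exchanges to move the edges that pass over $v$ to the rightmost lanes. Let $v$ occupy the interval spanned by the other lanes. These lanes carry all edges that end at $v$. Since the cutwidth is less than $\kappa$, there is at least one such lane, and there are enough of them for the edges that start at $v$.
\end{proof}

\section{Computing in polynomial space}\label{app:upper}

Let $\kk$ be $\Q$ or $\mathbb F_p$. As a left $R$-module, $B_w$ has a monomial basis of size $2^{|w|}$. The matrices of the right action and of the maps $\varepsilon_i$ are obtained by moving variables to the left, one tensor factor at a time. In a given internal degree, these matrices have at most exponential size, and their entries are computable in polynomial space.

Let $d_t$ be the differential of $G(\beta)$ in bidegree $(t,q)$, and let $\chi_t$ be the map $f\mapsto(x_if-fx_i)_{1\le i\le n}$ on the same space. Then $\Hom(R,G(\beta))$ is $\ker\chi_t$ in this bidegree, and
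\[
\dim\HH^{t,q}(\beta)=\dim(\ker\chi_t\cap\ker d_t)-\dim\ker\chi_{t-1}+\dim(\ker\chi_{t-1}\cap\ker d_{t-1}).
\]
Each term is given by the rank of a matrix. Ranks can be computed in space polylogarithmic in the size of the matrix~\cite{Mul}, so $\dim\HH^{t,q}(\beta)$ can be computed in polynomial space.

\end{document}
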